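\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\LIS}{LIS}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\step}[2]{\medskip\noindent\emph{\underline{Step #1:} #2}}

\title{The longest increasing subsequence of\\ uniform $2413$-avoiding permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\sigma_n$ be a uniform permutation of size $n$ avoiding the pattern $2413$. We prove that the length of its longest increasing subsequence satisfies
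\[\frac{\LIS(\sigma_n)}{n^{\alpha}}\xrightarrow[n\to\infty]{\dd}X,\]
where $X$ is a positive, finite and non-deterministic random variable, and $\alpha\approx0.8799$ is the only root in $(3/4,1)$ of
\[\Gamma\Big(1-\frac1{4\alpha}\Big)\,\Gamma\Big(1-\frac3{4\alpha}\Big)+\Gamma\Big(1-\frac1\alpha\Big)=0.\]
The proof compares the problem with a sum--max recursion on the growth-fragmentation of Brownian planar geometry, and computes the exponent of this recursion exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

Ulam's problem asks for the length $\LIS(\sigma)$ of the longest increasing subsequence of a uniform permutation $\sigma$. Its version for permutations avoiding one pattern was introduced by Deutsch, Hildebrand and Wilf \cite{DHW}, who solved it for the patterns of size three. There the answer is bounded, of order $\sqrt n$, or of order $n$. This paper answers the next question.
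\begin{itemize}
\item How long is the longest increasing subsequence of a uniform $2413$-avoiding permutation?
\end{itemize}
The pattern $2413$ and its mirror image $3142$ are the smallest patterns of size at least two that are neither a direct sum nor a skew sum. We show that they lead to a new exponent, which we determine, and to a random scaling limit.

\subsection{Scaling limit for the length of the longest increasing subsequence}

A permutation $\sigma$ \textbf{avoids $2413$} if there are no indices $i_1<i_2<i_3<i_4$ with $\sigma(i_3)<\sigma(i_1)<\sigma(i_4)<\sigma(i_2)$.

\begin{thm}[Scaling limit for uniform $2413$-avoiding permutations]\label{thm:main}
Let $\sigma_n$ be a uniform $2413$-avoiding permutation of size $n$. The equation
\begin{equation}\label{eq:alpha}
\Gamma\Big(1-\frac1{4\alpha}\Big)\,\Gamma\Big(1-\frac3{4\alpha}\Big)+\Gamma\Big(1-\frac1\alpha\Big)=0
\end{equation}
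has exactly one solution $\alpha$ in $(3/4,1)$, and $n^{-\alpha}\LIS(\sigma_n)$ converges in distribution to a random variable $X$. This variable lies in $(0,\infty)$ almost surely and has unbounded support.
\end{thm}

Taking the inverse preserves $\LIS$ and exchanges $2413$ with $3142$. A quarter turn of the diagram preserves $2413$ and exchanges increasing with decreasing subsequences. The theorem therefore also holds for the pattern $3142$, and for the longest decreasing subsequence. Equivalently, it describes both the largest independent set and the largest clique of the inversion graph of $\sigma_n$.

\paragraph{Earlier work on the class.}
Stankova \cite{Sta} showed that $2413$ is avoided by as many permutations as $1342$, and B\'ona \cite{Bon} computed their generating function. Madras and Y\i ld\i r\i m \cite{MY} studied longest monotone subsequences for patterns of size four and more. For $2413$ they report simulations, and they conjecture that for every pattern the longest monotone subsequence has linear mean. By Theorem~\ref{thm:main}, the true order for $2413$ is $n^\alpha$ instead. We know of no earlier determination, or prediction, of this exponent.

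\paragraph{Comparison with other exact exponents.}
The closest result, and the starting point of this work, is the theorem of Adhikari, Borga, Budzinski, Da Silva and S\'enizergues \cite{ABBDS}. Following the bounds of \cite{BBDFGMP,BDG}, they obtained the exponent and the scaling limit of $\LIS$ for samples of the Brownian separable permutons. For the symmetric permuton, which is the limit of uniform permutations avoiding \emph{both} $2413$ and $3142$, the duplication formula turns their equation into
\[\Gamma\Big(1-\frac1{2\alpha}\Big)\,\Gamma\Big(1-\frac1{2\alpha}\Big)+\Gamma\Big(1-\frac1\alpha\Big)=0,\qquad \alpha\approx0.8152 .\]
Allowing the pattern $3142$ thus replaces the pair $(\frac12,\frac12)$ by $(\frac14,\frac34)$. The model of \cite{ABBDS} is a Bienaym\'e--Galton--Watson tree with independent signs. Its $\LIS$ obeys a closed recursion, and R\'emy's algorithm couples its different sizes. We have neither tool here: we treat the uniform measure on the class itself, the permutations are not separable, and the underlying tree has infinitely many types.

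In another direction, Borga, Gwynne and Sol\'e-Pi \cite{BGS} found the exponent of $\LIS$ for Baxter permutations, where it is $3/4$, and for other families encoded by bipolar orientations. We do not use their methods.

\subsection{Some open questions and additional comments}

\paragraph{The law of $X$.}
The proof describes $X$ through a distributional fixed point equation and a conditioning. It does not give a formula for its law or its mean, and it would be interesting to find one.

\paragraph{Other models.}
The constants $\frac14$ and $\frac34$ come from the power $k^{-5/2}$ in \eqref{eq:w} below, which is typical of equations with one catalytic variable \cite{CC}. We therefore expect \eqref{eq:alpha} to appear in other optimization problems on structures counted by such equations.

\section{Proof strategy}\label{sec:strategy}

\subsection{Main results for permutations with many sites}

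From now on all permutations avoid $2413$, and $|\pi|$ is the size of $\pi$. An integer $g\in\{0,\dots,|\pi|\}$ is a \textbf{site} of $\pi$ if appending a last entry of value $g+\frac12$ creates no occurrence of $2413$. Both $0$ and $|\pi|$ are sites. We number the sites $0,1,\dots,k(\pi)$ from the bottom, and call $k(\pi)$ the \textbf{label} of $\pi$. Only the empty permutation has label $0$. Let $\P_k$ be the law on permutations of label $k$ that is proportional to $8^{-|\pi|}$. We will see that it is well defined and that $|\pi|$ has order $k^2$ under $\P_k$.

\begin{thm}[Existence of the exponent and scaling limit]\label{thm:exist}
There is $a\in(3/2,2]$ such that the law of $k^{-a}\LIS(\pi)$ under $\P_k$ converges, as $k\to\infty$, to that of a variable $Z_\infty\in(0,\infty)$. These laws have bounded moments of order $29/20$.
\end{thm}

\begin{thm}[Determination of the exponent]\label{thm:value}
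Equation \eqref{eq:alpha} has a unique solution $\alpha\in(3/4,1)$, and $a=2\alpha$.
\end{thm}

\subsection{A heuristic derivation of the exponent}

Cutting a permutation at its maximum produces two main parts. When both have large labels, they are close to forming either a direct sum or a skew sum, with equal probabilities. Their values of $\LIS$ are then combined by a sum or by a maximum.

The natural weight of the label $k$ is $w_k\approx k^{-5/2}$. If $\LIS\approx k^a$, then $\LIS$ has tail $y^{-3/(2a)}$ under the weights $w_k$, and tail $y^{-1/(2a)}$ under the weights $kw_k$. When the decomposition is summed against $kw_k$, the terms that involve only one part cancel. What remains is an interaction between two large parts, one carrying each of the two weights. This interaction must vanish, and that condition is \eqref{eq:alpha}.

\subsection{Organization of the proof}

Section~\ref{sec:prelim} sets up the decomposition. Section~\ref{sec:coupling} couples it, over one scale and with polynomial errors, to a growth-fragmentation with independent signs. Section~\ref{sec:exist} finds a fixed point of the limiting sum--max recursion, shows that errors made at different scales are not amplified, and proves Theorem~\ref{thm:exist} by a maximum principle. Section~\ref{sec:value} makes the heuristic above rigorous. Section~\ref{sec:size} passes from a fixed label to a fixed size. The sum--max viewpoint, and the plan of proving regularity before reading the exponent from a decomposition at the root, are taken from \cite{ABBDS}.

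\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Basic notation and inequalities}

The constant $C$ may change from line to line. We fix
\[q=7/5\qquad\text{and}\qquad p=29/20,\]
so that $4/3<q<p<3/2$. Let $\mathsf r\in[1,2]$. For martingale differences $D_t$ and non-negative variables $U_t$, the inequalities of von Bahr--Esseen \cite{vBE} and Burkholder--Davis--Gundy \cite{BDGun} state that
\begin{equation}\label{eq:vbe}
\E\Big|\sum_t D_t\Big|^{\mathsf r}\le2\sum_t\E|D_t|^{\mathsf r},\qquad
\Big\|\sum_t\E[U_t\mid\mathcal F_{t-1}]\Big\|_{\mathsf r}\le \mathsf r\Big\|\sum_tU_t\Big\|_{\mathsf r}.
\end{equation}
In particular, if the $U_t$ are independent given $\mathcal G$, with conditional $L^{\mathsf r}$ norms at most $u_t$, then
\begin{equation}\label{eq:fluct}
\Big\|\Big(\sum_t U_t-\sum_t u_t\Big)^+\Big\|_{\mathsf r}\le4\Big(\E\sum_t u_t^{\mathsf r}\Big)^{1/\mathsf r}.
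\end{equation}

\subsection{Decomposing a $2413$-avoiding permutation}

Decompositions of this class around the maximum go back to \cite{Sta}; see also \cite{Blo}. We prove the version that we need. A \textbf{block} is a set of entries with consecutive positions and consecutive values.

\begin{lem}[Decomposition at the maximum]\label{lem:dec}
Every non-empty permutation $\pi$ is obtained exactly once as follows. Take a possibly empty permutation $L$, append a new maximum, and do one of two things.
\begin{enumerate}
\item \emph{(Unary step.)} Stop. The sites of $\pi$ are those of $L$ and a new top site.
\item \emph{(Binary step.)} Write $k(L)=i+j$ with $i,j\ge0$. Append $j$ possibly empty blocks at the heights of the sites $i+j,\dots,i+1$ of $L$, in this order. Then append a block $R$ of label $r\ge1$ at the height of the site $i$. The sites of $\pi$ are the sites $0,\dots,i-1$ of $L$, the sites of $R$, and the top site. In particular $k(\pi)=i+r+1$.
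\end{enumerate}
The blocks are arbitrary $2413$-avoiding permutations.
\end{lem}

\begin{proof}
Write $\pi=L\,n\,M$ with $n=|\pi|$. An occurrence of $2413$ with its first entry in $L$ and its last two entries in $M$ exists if and only if some value of $L$ lies between two increasing entries of $M$. So there is none exactly when $M$ is a decreasing sequence of blocks, one for each gap between the values of $L$. There is no occurrence with three entries in $L$ and one in $M$ exactly when the non-empty blocks sit at sites of $L$. Any other occurrence lies inside $L$ or inside $M$. In the latter case it lies inside one block, because $2413$ is not a skew sum. This proves the bijection.

A height $g$ fails to be a site if and only if there are entries $e_1,e_2,e_3$, from left to right, with $e_3<e_1\le g<e_2$. This settles the unary case. In the binary case, let $g$ be at most the largest value of $R$. Such a triple then lies inside $L$ or inside $R$, and a triple inside $L$ cannot obstruct a height within the site $i$. Now let $g<n$ exceed the largest value of $R$. The value just above $R$ belongs to $L$, and together with $n$ and an entry of $R$ it forms such a triple.
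\end{proof}

We call the $j$ intermediate blocks \textbf{free}. Iterating Lemma~\ref{lem:dec} gives a tree, in which the children of a permutation are the non-empty ones among $L$, $R$ and the free blocks. A vertex $v$ carries a permutation $\pi_v$ of label $k_v$. Each vertex accounts for one entry of $\pi$, namely its maximum.

\subsection{Generating functions and the law of one step}

Set $\rho=8/9$ and
\begin{equation}\label{eq:w}
w_k=\frac{2\cdot4^{-k}}{(k+1)(k+2)}\binom{2k}{k}=\frac{2}{\sqrt\pi}k^{-5/2}\big(1+O(1/k)\big),\qquad \bar w_i=\sum_{j\ge0}\rho^jw_{i+j}.
\end{equation}
The sequence $w$ is decreasing, $\bar w_i=9w_i(1+O(1/i))$, and $\sum_k w_kz^k=z^{-2}\big(4z-\frac83+\frac83(1-z)^{3/2}\big)$. Hence $w_0=1$ and $\bar w_0=5/4$. With the relation $\bar w_i=w_i+\rho\bar w_{i+1}$, we get
\begin{equation}\label{eq:sums}
\sum_{r\ge1}w_r=\frac13,\qquad\sum_{r\ge1}rw_r=\frac43,\qquad\sum_{i\ge0}\bar w_i=2,\qquad\sum_{i\ge0}i\bar w_i=6.
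\end{equation}

\begin{lem}[Counting by label]\label{lem:gf}
We have $\sum_{k(\pi)=k}8^{-|\pi|}=(3/4)^kw_k$ and, with $y=\sqrt{1-z}$,
\begin{equation}\label{eq:G}
G_k(z):=\E_k\big[z^{|\pi|}\big]=\big((1-y)(1+y/3)\big)^k\,\frac{3+(2k+1)y}{3+y}.
\end{equation}
\end{lem}

\begin{proof}
Let $x=z/8$, $P(u)=\sum_\pi x^{|\pi|}u^{k(\pi)}$ and $F=P(1)$. By \cite{Sta,Bon},
\begin{equation}\label{eq:bona}
F=\frac{32x}{1+20x-8x^2-(1-8x)^{3/2}}=\frac{32(1+y)}{(3+y)^3}.
\end{equation}
Lemma~\ref{lem:dec} gives
\[P(u)=1+xuP(u)+xu\,(P(u)-1)\,\frac{uP(u)-FP(F)}{u-F}.\]
At $u=1$ this says $xFP(F)=F-1$. Substituting back, we find $F(u-1)(P-1)=xuP(uP-F)$. With $b=(3+y)/4$, formula \eqref{eq:bona} shows that the discriminant of this quadratic equation is $F^2(1-bu)^2(1-(1-y)bu)$. Since $P$ is a power series in $u$,
\[P(u)=\frac{F}{2xu^2}\Big((1+x)u-1+(1-bu)\sqrt{1-(1-y)bu}\Big).\]
The coefficient of $u^k$ is $(3/4)^kw_k$ times the right-hand side of \eqref{eq:G}.
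\end{proof}

Let $\P_\free(\pi)=\frac{27}{32}8^{-|\pi|}$, which is a probability law on all permutations. The label has an exponential tail under $\P_\free$. By Lemmas~\ref{lem:dec} and~\ref{lem:gf}, the step at the root has law
\begin{equation}\label{eq:step}
\P_k(\text{unary})=\frac{w_{k-1}}{6w_k},\qquad\P_k(i,r,j)=\frac{\rho^jw_{i+j}w_r}{6w_k}\quad(i+r+1=k).
\end{equation}
Given the step, $L$, $R$ and the free blocks are independent. The first two have the laws attached to their labels, and the free blocks have law $\P_\free$.

An \textbf{exploration} reveals one vertex at a time, starting from the root. Revealing a vertex means revealing its step and the labels of its children. The next vertex may be chosen using the past and auxiliary randomness. The vertices that have been reached but not explored are \textbf{pending}. Given the exploration, their permutations are independent with laws $\P_{k_v}$. We will often use that $\LIS$ is subadditive under partitions of the entries.

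\begin{lem}[The size under $\P_k$]\label{lem:size}
Let $V(k)=\frac19k(2k+7)$ and $h(k)=\frac4{81}k(k-1)(2k+5)$.
\begin{enumerate}
\item We have $\E_k|\pi|=V(k)$ and $(\E_k|\pi|^p)^{1/p}\le Ck^2$. With sums over the children of the root,
\begin{equation}\label{eq:harm}
\E_k\sum_vV(k_v)=V(k)-1,\qquad\E_k\sum_vh(k_v)=h(k)\qquad(k\ge1).
\end{equation}
\item Let $g(t)=\frac{2}{27\sqrt\pi}t^{-5/2}e^{-1/(9t)}\one_{t>0}$. Then $\sup_n|k^2\P_k(|\pi|=n)-g(n/k^2)|\to0$ as $k\to\infty$.
\item With $h_*=\E_\free h(k(\pi))$, we have $\P_\free(|\pi|=n)\sim\frac{3h_*}{4\sqrt\pi}n^{-5/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Expanding \eqref{eq:G} gives $G_k=1-V(k)y^2+h(k)y^3+O(k^4y^4)$ for $k|y|\le1$. This identifies the mean. It also shows that $G_k-1+V(k)y^2\le Ck^3y^3$ for all $y\in[0,1]$, since $G_k\le1$. Taking $z=1-1/t$ yields $\P_k(|\pi|\ge2t)\le Ck^3t^{-3/2}$, hence the $L^p$ bound. The identities \eqref{eq:harm} are the coefficients of $y^2$ and $y^3$ in $G_k=z\,\E_k\prod_vG_{k_v}$.

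The function $(1-y)(1+y/3)=\frac23(1-y)+\frac z3$ generates an aperiodic probability law. At $z=e^{\mathrm i\theta}$ with $|\theta|\le\pi$, its modulus is at most $\exp(-\sqrt{|\theta|}/C)$. Moreover $G_k(e^{-\lambda/k^2})\to e^{-2\sqrt\lambda/3}(1+2\sqrt\lambda/3)$ for $\operatorname{Re}\lambda\ge0$, and this is the Laplace transform of $g$. Fourier inversion and dominated convergence give the second item. The third is singularity analysis of \eqref{eq:bona}, since the coefficient of $y^3$ in $\frac{27}{32}F=\E_\free G_{k(\pi)}$ is $h_*$.
\end{proof}

In a binary step, the \textbf{heavy} child is $L$ if $i\ge r$ and $R$ otherwise. The other one is \textbf{light}, and we put $d=i\wedge r$. In a unary step, $L$ is heavy and $d=j=0$. The heavy label $k'$ lies in $[k-1-d,\,k-1-d+j]$, so $k'\ge(k-1)/2$. The light label lies in $[d,d+j]$. Given $(i,r)$, each value $j$ has probability at most $\rho^j$. Define
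\[\lambda_k=\tfrac{\sqrt\pi}{6}k^{3/2},\qquad\Lambda(\dd x)=(x(1-x))^{-5/2}\one_{0<x<1/2}\,\dd x.\]
By \eqref{eq:w} and \eqref{eq:step}, we always have $\P_k(d)\le C(1+d)^{-5/2}$, and
\begin{equation}\label{eq:d}
\lambda_k\P_k(d)=\frac1k\Big(\frac dk\Big(1-\frac dk\Big)\Big)^{-5/2}\big(1+O(1/d)\big)\qquad\text{for }1\le d<\tfrac{k-1}2 .
\end{equation}
Consequently, for fixed $s>3/2$ and all $m\ge1$,
\begin{equation}\label{eq:light}
\E_k\Big[1+\sum_{v\text{ not heavy}}k_v^s\,;\ d\le m\Big]\le Cm^{s-3/2}.
\end{equation}
Let $\zeta=V(k')/V(k)-1$. Applying \eqref{eq:d} to the light child in the first identity of \eqref{eq:harm} gives
\begin{equation}\label{eq:drift}
\lambda_k\E_k\zeta=-\int x^2\Lambda(\dd x)+O(k^{-1/2}).
\end{equation}
As $V$ is quadratic and $\E_k(k'-k)^2=O(k^{1/2})$, it follows that $\E_k[k'-k]=O(k^{-1/2})$.

\subsection{The sign of a large step}

In a binary step, $R$ lies to the right of $L$, but in general neither above nor below it. We now show that removing a small part of $L$ repairs this.

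Consider a binary step with $i=l$ large, and mark the site $l$ of $L$. Follow heavy children down from $L$. The height of the mark is a site of each permutation that we meet. Stop at the first one, called $L'$, in which it is the top site or the bottom site. The \textbf{sign} of the step is $\oplus$ in the first case and $\ominus$ in the second. Accordingly, $L'$ and $R$ form a direct sum or a skew sum. We abort if a label falls outside $[l-l^{9/10},l+l^{9/10}]$, or after $C_0l$ steps, where $C_0$ is a large constant. We call this exploration \textbf{resolving} the step.

\begin{lem}[Signs are asymptotically fair]\label{lem:sign}
Given $(i,r)$ with $i=l$, each of the two signs is obtained with probability $\frac12+O(l^{-1/6})$.
\end{lem}

\begin{proof}
In a permutation of label $k$, describe the mark by its number $b$ and its depth $t=k-b$. Suppose that $0<b<k$, and let $(i,r,j)$ now denote the current step. By Lemma~\ref{lem:dec}:
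\begin{itemize}
\item a unary step keeps $b$ and replaces $t$ by $t-1$;
\item if $R$ is heavy, $b$ becomes $(b-i)^+$, and $t$ becomes $t-1$ unless $b\le i$;
\item in a binary step with $L$ heavy, $b$ becomes $b\wedge i$ and $t$ becomes $j+(t-1-r)^+$.
\end{itemize}
Thus $b$ never increases, and at each step it decreases with probability bounded below. For $C_0$ large, running out of time is therefore exponentially unlikely. The label has drift $O(l^{-1/2})$ and increments bounded in $L^{4/3}$. By \eqref{eq:vbe} and Doob's inequality, it leaves its window with probability $O(l^{-1/5})$.

Consider the chain that moves from $t\ge1$ to $t-1$ or to $j+(t-1-r)^+$, with probability $\frac12$ each. Here $j\ge0$ and $r\ge1$ are independent, with laws $\rho^j/9$ and $3w_r$, hence with means $8$ and $4$. Start the chain from a copy of $j$. By \eqref{eq:step}, the initial depth and each step of the resolution can be coupled with those of the chain, with error probability $O(1/l)$. We do so for $\sqrt l$ steps. The bottom can be reached in that time only if the depth exceeds $l/2$, which has probability $O(l^{-1/2})$ by Markov's inequality.

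In both processes, the increments of the depth are bounded below by $-1+(j-r)\one_{\text{third case}}$. These variables are bounded in $L^{4/3}$, and have conditional mean at least $\frac12$ when $l$ is large. Applying \eqref{eq:vbe} on dyadic time intervals, the probability that the depth first hits $0$ after time $\sqrt l$ is $O(l^{-1/6})$.

It remains to show that $\mathsf p:=\E f(j)$ equals $\frac12$, where $f(t)$ is the probability that the chain hits $0$ from $t$. The positive drift gives $f(t)\to0$. Put $S(T)=\sum_{t<T}f(t)$. Summing the one-step equation for $f$ over $1\le t\le T$, we get
\[S(T+1)-1=\tfrac12S(T)+\tfrac12\E\big[(r\wedge T)f(j)+S(j+(T-r)^+)-S(j)\big].\]
Subtract $S(T)$ and let $T\to\infty$, using $|S(j+(T-r)^+)-S(T)|\le j+r$. Since $\E S(j)=\sum_tf(t)\rho^{t+1}=8\mathsf p$, we obtain $-1=\frac12(4\mathsf p-8\mathsf p)$.
\end{proof}

\subsection{From first moments to higher moments}

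For $s\in(3/2,2]$, let $\mathrm H(s)$ be the statement that $\E_k\LIS=O(k^s)$. Lemma~\ref{lem:size} shows that $\mathrm H(2)$ holds.

\begin{lem}[Moment bound]\label{lem:mom}
If $\mathrm H(s)$ holds, then $(\E_k\LIS^p)^{1/p}=O(k^s)$.
\end{lem}

\begin{proof}
For large $m\le k$, explore until all pending labels are below $m$. Let $N$ be the number of explored vertices. We claim that
\begin{equation}\label{eq:line}
\Big\|N+\sum_{v\text{ pending}}k_v^s\Big\|_p\le Cm^{s-2}k^2 .
\end{equation}
The sum of $V(k_v)$ over pending vertices is at most the conditional mean of $|\pi|$. Hence $\|\sum k_v^2\|_p\le Ck^2$, which handles the labels $k_v\ge m/4$.

For the $t$-th explored vertex, put $U_t=\sum k_v^2$ and $U'_t=1+\sum k_v^s$, with sums over its children of label below $m/4$. These children are not heavy. By \eqref{eq:d}, given the past, $U_t$ has mean at least $m^{1/2}/C$, while $U'_t$ has mean $O(m^{s-3/2})$ and $p$-th moment $O(m^{sp-3/2})$. The second inequality of \eqref{eq:vbe} gives $\|N\|_p\le Cm^{-1/2}k^2$. The first then gives
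\[\Big\|\sum_tU'_t\Big\|_p\le Cm^{s-3/2}\|N\|_p+C\big(m^{sp-3/2}\E N\big)^{1/p}\le Cm^{s-2}k^2,\]
which proves \eqref{eq:line}.

Take $m=\lceil\theta k\rceil$ with $\theta$ small, and let $M=\max_{1\le l<k}l^{-s}(\E_l\LIS^p)^{1/p}$. Since $sp>2$, we have $\E\sum k_v^{sp}\le Cm^{sp-2}k^2$. By subadditivity, $\mathrm H(s)$, \eqref{eq:line} and \eqref{eq:vbe},
\[k^{-s}(\E_k\LIS^p)^{1/p}\le C\theta^{s-2}+C\theta^{s-2/p}M .\]
Choose $\theta$ with $C\theta^{s-2/p}\le\frac12$ and conclude by induction on $k$.
\end{proof}

\section{Coupling with a signed growth-fragmentation}\label{sec:coupling}

\subsection{The cell system}

Take a Poisson process of atoms $(t,x)$ with intensity $\dd t\,\Lambda(\dd x)$, and give each atom an independent fair sign. Define the L\'evy process
\begin{equation}\label{eq:xi}
\xi_t=\lim_{\eta\to0}\Big(\sum_{\text{atoms up to time }t}\log(1-x)\one_{x\ge\eta}+t\int_\eta^{1/2}x(1-x)\Lambda(\dd x)\Big).
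\end{equation}
A \textbf{cell} born with size $y$ has size $ye^{\xi_t}$ at age $t$. At each atom it splits off a daughter, which receives the fraction $x$ of its size, and the split carries the sign of the atom. Daughters evolve independently by the same rule. Up to a time change, and forgetting the signs, this is the growth-fragmentation that Bertoin, Curien and Kortchemski found in random triangulations \cite{BCK}; see also \cite{BCR}. We only use its definition.

Fix $\eps_0=200^{-14}$. Start from one cell of size $1$, and \textbf{freeze} each cell as soon as its size is at most $\eps_0$, possibly at birth. We run the unfrozen cells one after another on a single time axis, and write $X_t$ for the size of the running cell. Let $A_1\in[\eps_0/2,\eps_0]$ be the final size of the first cell, and let $A_2\ge A_3\ge\cdots$ be the final sizes of the others.

\begin{lem}[The system terminates]\label{lem:cells}
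The total running time, the number of cells that are run, and $\sup_tX_t$ have finite means. Moreover $\E\sum_iA_i^2\le1$, and therefore
\begin{equation}\label{eq:contr}
\Big(\E\sum_iA_i^{sq}\Big)^{1/q}\le\frac1{200}\qquad\text{for all }s\ge3/2.
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa(s)=\int\big(x^s+(1-x)^s-1+sx(1-x)\big)\Lambda(\dd x)$. The integrand vanishes for $s=2$ and $s=3$, and is strictly convex in $s$. So $\kappa(2)=0$ and $\kappa(5/2)<0$. For these two values of $s$, the sum of the $s$-th powers of all current sizes, minus $\kappa(s)\int_0^tX_u^s\,\dd u$, is a non-negative local martingale. With $s=5/2$ we get $\E\int X_t^{5/2}\dd t<\infty$ and $\P(\sup X_t>y)\le y^{-5/2}$. This proves the first sentence, since $X_t>\eps_0$ and unfrozen daughters are born at rate $O(X_t^{3/2})$. With $s=2$ we get $\E\sum A_i^2\le1$. Finally $A_i^{sq}\le\eps_0^{1/10}A_i^2$.
\end{proof}

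Call a finite set of frozen cells \textbf{positive} if the lineages of any two of them separate at a split of sign $\oplus$. For non-negative numbers $(y_i)$, define
\[\Phi(y_i)=\sup\Big\{\sum_{i\in I}y_i:\ I\text{ positive}\Big\}.\]
The random map $\Phi$ is non-decreasing, subadditive and homogeneous, and $\sup y_i\le\Phi(y_i)\le\sum y_i$.

\subsection{The coupling}

Fix $s_0\in(3/2,2]$. We will represent some cells by pending vertices. Such a representation is \textbf{faithful} if the permutations of any two representatives form a direct sum when the two lineages separate at a $\oplus$ split, and a skew sum otherwise. Pending vertices that represent no cell are called \textbf{debris}.

We first treat one cell, without freezing. Running a chain on the integers at a rate that makes its logarithm close to a L\'evy process is an idea from \cite{BK}.

\begin{lem}[Coupling one cell]\label{lem:one}
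There is $\delta_1>0$ such that, for large $l$, a cell of initial size $1$ and an exploration under $\P_l$ can be run in a common filtration with the following property. With probability $1-O(l^{-\delta_1})$, up to and including the first time that $t=l^{\delta_1}$ or $|\xi_t|\ge\delta_1\log l$:
\begin{enumerate}
\item The cell and finitely many of its daughters are faithfully represented. Each label equals $l$ times the corresponding size, up to a factor in $[1-l^{-\delta_1},1+l^{-\delta_1}]$.
\item The $s_0$-th powers of the sizes of the other daughters add up to at most $l^{-\delta_1}$.
\item The number of explored vertices plus $\sum_{v\text{ debris}}k_v^{s_0}$ is at most $l^{s_0-\delta_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eta=l^{-1/100}$. Let $K=K_t$ be the label of the vertex representing the cell, and explore this vertex at rate $\lambda_K$. Its step is \emph{small} if $d<\eta K$, and we then move to the heavy child. Otherwise it is \emph{big}, and we resolve it instantaneously. Of the two vertices $L'$ and $R$, the one on the heavy side then represents the cell, and the other represents a new daughter. We stop the exploration, and declare failure, if a resolution aborts, if a coupling below fails, or if $K_t/(le^{\xi_t})$ leaves $[\frac12,2]$. In this proof $O^*$ hides factors $l^{C\delta_1}$ with $C$ absolute.

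By \eqref{eq:d}, we can arrange that big steps occur exactly at the atoms with $x\ge\eta$, and that $d=\lceil xK\rceil$, except for failures at rate $O(\eta^{-5/2}/K)$. The expected number of these atoms is $O^*(\eta^{-3/2})$. By Lemma~\ref{lem:sign}, the sign of each big step can be made equal to that of its atom, except with probability $O^*((\eta l)^{-1/6})$. The representation is then faithful. The two new labels are $(1-x)K$ and $xK$, up to factors $1+O^*((\eta l)^{-1/10})$.

For the small steps, \eqref{eq:d} gives $\lambda_K\E_K[\zeta^2;\text{small}]=O(\eta^{1/2})$. In a big step, $\zeta=(1-d/K)^2-1+O((1+j)/K)$. Subtracting the big steps from \eqref{eq:drift}, and using $|\log(1+\zeta)-\zeta|\le C\zeta^2$, we find
\[\lambda_K\E_K\big[\tfrac12\log(1+\zeta);\text{small}\big]=\int_\eta^{1/2}x(1-x)\Lambda(\dd x)+O(\eta^{1/2}).\]
Compare this with \eqref{eq:xi}. The process $\frac12\log(V(K_t)/V(l))-\xi_t$ is the sum of three terms: a drift of rate $O(\eta^{1/2})$, a martingale whose variance grows at rate $O(\eta^{1/2})$, and the errors made at big steps. The latter have expected total $O^*(\eta^{-3/2}(\eta l)^{-1/10})$.

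The sum in the second item has mean $O^*(\eta^{s_0-3/2})$. A resolution takes $O^*(l)$ steps, so by \eqref{eq:light} the quantity in the third item has mean
\[O^*\big(l^{3/2}(\eta l)^{s_0-3/2}+\eta^{-3/2}\,l\cdot l^{s_0-3/2}\big)=l^{s_0}\,O^*\big(\eta^{s_0-3/2}+\eta^{-3/2}l^{-1/2}\big).\]
Every error above is $O^*$ of a negative power of $l$ that depends only on $s_0$. The inequalities of Markov and Doob finish the proof when $\delta_1$ is small.
\end{proof}

\begin{prop}[Coupling over one scale]\label{prop:coupling}
There is $\delta>0$ such that, for large $k$, the cell system can be coupled with an exploration under $\P_k$ as follows. Given the $\sigma$-field $\mathcal G$ generated by both, the pending permutations are independent with laws $\P_{k_v}$. On an event $\mathcal E\in\mathcal G$ of probability $1-O(k^{-\delta})$, a finite set $J$ of frozen cells is represented by pending permutations $(\pi_i)_{i\in J}$ with labels $k_i$, and:
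\begin{enumerate}
\item $|k_i/(kA_i)-1|\le k^{-\delta}$ for $i\in J$, and $\sum_{i\notin J}A_i^{s_0}\le k^{-\delta}$.
\item $N+\sum_{v\text{ debris}}k_v^s\le k^{s-\delta}$ for all $s\in[s_0,2]$, where $N$ is the number of explored vertices.
\item $0\le\LIS(\pi)-\Phi\big(\LIS(\pi_i)\one_{i\in J}\big)\le\Delta:=N+\sum_{v\text{ debris}}\LIS(\pi_v)$.
\end{enumerate}
We set $J=\emptyset$ outside $\mathcal E$.
\end{prop}

\begin{proof}
Take $\delta=\delta_1/5$. By Lemma~\ref{lem:cells}, with probability $1-O(k^{-\delta})$ the running time, the number of cells that are run and all sizes are at most $k^\delta$. Apply Lemma~\ref{lem:one} to each of these cells in turn, from its representative at birth until it freezes. Stop exploring at the first failure. The starting labels lie in $[\eps_0k/2,2k^{1+\delta}]$, so the lemma covers the whole life of each cell. Adding up at most $k^\delta$ errors gives the first item, and the second for $s=s_0$. In particular all debris labels are at most $k$, so the second item extends to larger $s$. By faithfulness, the entries of the $\pi_i$ together form a pattern whose $\LIS$ is exactly $\Phi(\LIS(\pi_i)\one_{i\in J})$. This gives the third item.
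\end{proof}

By the first item, any fixed $i$ belongs to $J$ with probability tending to $1$.

\begin{lem}[Moments of the frozen sizes]\label{lem:Amom}
For every $s>3/2$ we have $\|\sum_iA_i^s\|_p<\infty$.
\end{lem}

\begin{proof}
We have $\sum_{i\in J}V(k_i)\le\E[|\pi|\mid\mathcal G]$. Lemma~\ref{lem:size} and Fatou's lemma give the case $s=2$, which also controls the sizes $A_i\ge\eps_0/2$ for any $s$. The cells of size $y<\eps_0/2$ are frozen at birth, and appear at a rate comparable to $X_t^{3/2}y^{-5/2}\dd y\,\dd t$. So for each power above $3/2$, the sum of that power of their sizes has a compensator comparable to $\int X_t^{3/2}\dd t$. We apply \eqref{eq:vbe} in continuous time. The second inequality, with the power $2$, shows that this integral is in $L^p$. The first, with the powers $s$ and $sp$, concludes.
\end{proof}

\section{Existence of the exponent and scaling limit}\label{sec:exist}

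In this section we prove Theorem~\ref{thm:exist}.

\subsection{A fixed point}

The next equation is a recursive distributional equation of max type, in the terminology of \cite{AB}.

\begin{lem}[Existence of a fixed point]\label{lem:fixed}
There are $a\in(3/2,2]$ and an almost surely positive $Y\in L^q$ such that
\begin{equation}\label{eq:fixed}
Y\overset{\dd}{=}\Phi(A_i^aY_i),
\end{equation}
where the $Y_i$ are i.i.d.\ copies of $Y$, independent of the cell system.
\end{lem}

\begin{proof}
The frozen daughters of the first cell that are born at $\oplus$ splits are pairwise compatible in the definition of $\Phi$, and $\int x^{3/2}\Lambda(\dd x)=\infty$. Hence $\E\Phi(A_i^s)\to\infty$ as $s\downarrow3/2$. Fix $s_1\in(3/2,2]$ with $\E\Phi(A_i^{s_1})\ge1$.

Let $\mathcal M$ be the set of laws on $[0,\infty)$ with mean $1$ and $L^q$ norm at most $M$. It is convex and weakly compact. If the $Y_i$ have law $\mu\in\mathcal M$, then $s\mapsto\E\Phi(A_i^sY_i)$ is continuous and strictly decreasing. It is at least $1$ at $s_1$ by Jensen's inequality, and at most $1$ at $2$ by Lemma~\ref{lem:cells}. Let $s(\mu)$ be the point where it equals $1$, and let $T\mu$ be the law of $\Phi(A_i^{s(\mu)}Y_i)$. Since $|\Phi(y_i)-\Phi(y_i')|\le\sum|y_i-y'_i|$, both $s(\cdot)$ and $T$ are continuous on $\mathcal M$. By \eqref{eq:vbe} and \eqref{eq:contr}, the $L^q$ norm of $T\mu$ is at most $\|\sum A_i^{s_1}\|_q+M/50$. So $T$ maps $\mathcal M$ to itself for large $M$, and it has a fixed point by the Schauder--Tychonoff theorem. Finally $\Phi(A_i^aY_i)>0$ almost surely, because infinitely many $A_i$ are positive and $\P(Y>0)>0$.
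\end{proof}

We fix such a pair $(a,Y)$, and use Proposition~\ref{prop:coupling} with $s_0=a$. Write $Z(\pi)=k(\pi)^{-a}\LIS(\pi)$, and let $Z_k$ denote this variable under $\P_k$. Put
\[e_k^+=k^{-a}\big\|\LIS(\pi)-\Phi(\LIS(\pi_i)\one_{i\in J})\big\|_q,\qquad e_k^-=0.\]
After decreasing $\delta$ once and for all, we have $a-\delta>3/2$ and
\begin{equation}\label{eq:err}
\Big\|\sum_{i\notin J}A_i^a\Big\|_q=O(k^{-\delta}),\qquad e_k^+=O(k^{s-a-\delta})\ \text{ whenever $\mathrm H(s)$ holds with $s\in[a,2]$}.
\end{equation}
Indeed, on $\mathcal E$ this follows from Proposition~\ref{prop:coupling}, Lemma~\ref{lem:mom} and Minkowski's inequality given $\mathcal G$. Outside $\mathcal E$ we use H\"older's inequality and the $L^p$ bounds of Lemmas~\ref{lem:mom} and~\ref{lem:Amom}.

\subsection{The stability lemma}

For real $c$, define
\[D^\pm(k,c)=\inf\big\|\big(\pm(Z_k-cY)\big)^+\big\|_q,\]
where the infimum runs over couplings of $Z_k$ and $Y$. It is attained by the monotone coupling. The next lemma propagates a comparison with $cY$ to all larger scales, at a small cost in $c$. In its statement, one sign is chosen and used throughout.

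\begin{lem}[Stability]\label{lem:stab}
Let $\gamma\in[-\delta,\frac12]\setminus\{0\}$. There are constants $C_1$, $C_\gamma$ and $m_\gamma$ with the following property. Let $c\ge0$, $\eps>0$, $m\ge m_\gamma$, and put $\eps_k=\eps(k/m)^\gamma$. Suppose that
\[D^\pm(k,c)\le\eps_k\quad\text{for }k\le m,\qquad C_1ck^{-\delta}+e_k^\pm\le\eps_k/2\quad\text{for }k>m.\]
Then $D^\pm\big(k,\,c\pm C_\gamma(\eps\vee\eps_k)\big)\le\eps_k$ for all $k>m$.
\end{lem}

\begin{proof}
\step{1}{One scale.} We claim that for large $k$, any $c'\ge0$ and any $u>0$,
\begin{equation}\label{eq:onestep}
D^\pm(l,c')\le u(k/l)^\delta\ \text{ for all }l\le k/2\quad\Longrightarrow\quad D^\pm(k,c'\pm C_1u)\le\tfrac u4+C_1c'k^{-\delta}+e^\pm_k .
\end{equation}
Work given $\mathcal G$. For $i\in J$, couple $Z(\pi_i)$ optimally with a copy $Y_i$ of $Y$. For $i\notin J$, take fresh copies. The $Y_i$ are then i.i.d.\ and independent of $\mathcal G$, so we may realize $Y$ as $\Phi(A_i^aY_i)$. Let
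\[U=\sum_{i\in J}(k_i/k)^a\big(\pm(Z(\pi_i)-c'Y_i)\big)^+ .\]
For $i\in J$, the ratio of $(k_i/k)^a$ to $A_i^a$ is within $3k^{-\delta}$ of $1$. By subadditivity of $\Phi$, for the two respective signs,
\begin{align*}
Z(\pi)&\le c'Y+U+3c'k^{-\delta}Y+k^{-a}\big(\LIS(\pi)-\Phi(\LIS(\pi_i)\one_{i\in J})\big),\\
c'Y&\le Z(\pi)+U+3c'k^{-\delta}Y+c'\sum_{i\notin J}A_i^aY_i .
\end{align*}
By \eqref{eq:err}, the last two terms of each line have total $L^q$ norm at most $C_1c'k^{-\delta}+e_k^\pm$. Since $k_i\le k/2$, the $i$-th term of $U$ has conditional $L^q$ norm at most $2uA_i^{a-\delta}$. By \eqref{eq:fluct} and \eqref{eq:contr},
\[\Big\|\Big(U-2u\sum_iA_i^{a-\delta}\Big)^+\Big\|_q\le\frac u{25}.\]
As $Y>0$, dominated convergence gives $\|(2\sum A_i^{a-\delta}-C_1Y)^+\|_q\le\frac18$ for $C_1$ large. Thus $\|(U-C_1uY)^+\|_q\le u/4$, which proves \eqref{eq:onestep}.

\step{2}{Iteration.} Let $b_n=2C_1\eps\sum_{t=1}^n2^{t\gamma}$. We prove by induction that $D^\pm(k,c\pm b_n)\le\eps_k$ for $k\le2^nm$. The case $n=0$ is the hypothesis. Let $2^{n-1}m<k\le2^nm$. Then $b_n\le C_\gamma(\eps\vee\eps_k)$ and $C_1\eps_k\le b_n-b_{n-1}$. If $c'=c\pm b_{n-1}$ is negative, there is nothing to prove. Otherwise \eqref{eq:onestep} applies with $u=\eps_k$, because $\gamma\ge-\delta$. It gives
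\[D^\pm(k,c\pm b_n)\le\tfrac34\eps_k+C_1b_nk^{-\delta}\le\big(\tfrac34+C_1C_\gamma m^{-\delta}\big)\eps_k,\]
which is at most $\eps_k$ for large $m$.
\end{proof}

\begin{prop}[The order of magnitude]\label{prop:order}
The sequence $(Z_k)$ is bounded in $L^p$, and $D^-(k,c)\to0$ for some $c>0$.
\end{prop}

\begin{proof}
Suppose that $\mathrm H(s)$ holds with $s\in[a,2]$. Choose $\gamma\ne0$ in $[s-a-\delta,\,s-a-\delta/2]$. By \eqref{eq:err}, Lemma~\ref{lem:stab} applies with the sign $+$, $c=0$, $m=m_\gamma$ and $\eps$ large. It gives $\|Z_k\|_q=O(1\vee k^\gamma)$, hence $\mathrm H(a\vee(s-\delta/2))$. Starting from $\mathrm H(2)$, we reach $\mathrm H(a)$ in finitely many rounds. Lemma~\ref{lem:mom} gives the first claim.

For the second, take the sign $-$, $\gamma=-\delta$ and $\eps=c/(2C_{-\delta})$. The condition on $k>m$ holds for a large $m$ that does not depend on $c$. For $k\le m$ we have $Z_k\ge m^{-a}$, so $D^-(k,c)\le\|(cY-m^{-a})^+\|_q=o(c)$ as $c\to0$. The lemma thus applies for small $c$, and gives $D^-(k,c/2)\to0$.
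\end{proof}

\subsection{Limit families}

Let $W$ be the $L^q$ Wasserstein distance. By Proposition~\ref{prop:order}, the laws of the $Z_k$ form a relatively compact set for $W$.

\begin{lem}[Continuity in the label]\label{lem:equi}
If $k,\tilde k\to\infty$ with $\tilde k/k\to1$, then $W(Z_k,Z_{\tilde k})\to0$.
\end{lem}

\begin{proof}
Fix $\eta\in(0,\frac12)$. Under $\P_k$, follow heavy children at rate $\lambda_K$, where $K=K_t$ is the current label. Stop at the time $\tau$ of the first step with $d\ge\eta K$. The proof of Lemma~\ref{lem:one}, with the resolutions omitted, shows that $\tau$ and $(K_t/k)_{t<\tau}$ converge jointly in law. Their limits are the time of the first atom with $x\ge\eta$, and the process $e^\xi$ before that time. The same holds from $\tilde k$. So we can couple the two paths in such a way that the ratio of their labels just before the last step tends to $1$ in probability.

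Condition on such a label $K$. By \eqref{eq:step}, in the last step the variable $d$ is asymptotically independent of $j$ and of the side of the heavy child, and $j$ is tight. By \eqref{eq:d}, the law of the next label is thus within $o(1)$ in total variation of that of $\lfloor(1-x)K\rfloor$, where $x$ has law $\Lambda(\,\cdot\mid x\ge\eta)$. Hence the two paths can be made to end at the same label with probability tending to $1$. We then attach the same permutation to both.

By $\mathrm H(a)$ and \eqref{eq:light}, the vertices of a path and their other children contribute to $\LIS$ at mean rate $O(K^a)$. As $k\to\infty$ and then $\eta\to0$, we have $\tau\le\eta$ and $\sup_{t<\tau}K_t\le2k$ with probability tending to $1$. On this event the contribution has mean $O(\eta k^a)$. So the two laws are asymptotically equal in the weak sense, and the $L^p$ bound turns this into convergence for $W$.
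\end{proof}

Let $\mathcal K$ be the set of families of laws $\mu=(\mu_x)_{x>0}$ that arise as locally uniform limits of $x\mapsto\mathrm{Law}(Z_{\lceil xk\rceil})$ along sequences $k\to\infty$. By Lemma~\ref{lem:equi} and the Arzel\`a--Ascoli theorem, every sequence has such a subsequential limit. The set $\mathcal K$ is compact, invariant under dilations of $x$, and uniformly equicontinuous in $\log x$. Passing to the limit in Proposition~\ref{prop:coupling} and \eqref{eq:err}, each $\mu\in\mathcal K$ satisfies
\begin{equation}\label{eq:family}
\mu_1=\mathrm{Law}\big(\Phi(A_i^aZ'_i)\big),
\end{equation}
where the $Z'_i$ are independent with laws $\mu_{A_i}$ given the cell system.

\subsection{The maximum principle}

We now show that an extremal comparison constant can be improved unless it is attained. This strategy is modeled on the uniqueness proof for the Liouville quantum gravity metric \cite{GM}.

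\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $c_*$ be the largest $c$ such that $\mu_x$ stochastically dominates $cY$ for all $\mu\in\mathcal K$ and all $x$. By Proposition~\ref{prop:order}, $0<c_*<\infty$. Let $\mu^*$ be the law of $c_*Y$. In the first two steps we assume, for a contradiction, that the constant family equal to $\mu^*$ is not in $\mathcal K$.

\step{1}{The domination is almost surely strict.} By compactness and dilation invariance, there are $\eta>0$ and $B>1$ such that, for every $\mu\in\mathcal K$, every interval $[x/B,xB]$ contains a point $x'$ with $W(\mu_{x'},\mu^*)>2\eta$. Fix $\mu\in\mathcal K$. By equicontinuity, the set $O=\{x:W(\mu_x,\mu^*)>\eta\}$ contains an interval of fixed logarithmic length around each such point. Hence $\Lambda\{x:xy\in O\}=\infty$ for every $y>0$.

In \eqref{eq:family}, couple each $Z'_i$ monotonically with $Y_i$, so that $Z'_i\ge c_*Y_i$. Put $Z'=\Phi(A_i^aZ'_i)$ and $Y=\Phi(A_i^aY_i)$. If $A_i\in O$, then the uniform $L^p$ bound shows that $Z'_i>c_*Y_i$ with conditional probability bounded below. So almost surely, for every $t>0$, the first cell has a daughter $i$ that is born before time $t$ at a $\oplus$ split and satisfies $Z'_i>c_*Y_i$.

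Take $t$ so small that all daughters born before $t$ are frozen at birth, and that their weights $A_i^aY_i$ add up to less than $Y/2$. A positive set of weight above $Y/2$ must contain some other cell. Its members among these early daughters are therefore all born at $\oplus$ splits, and the set stays positive when we add the daughter $i$ found above. It follows that
\[Z'\ge c_*Y+A_i^a(Z'_i-c_*Y_i)>c_*Y\qquad\text{almost surely}.\]

\step{2}{Improving the constant.} Define $D^-(\mu_1,c)$ as before, with $\mu_1$ in place of the law of $Z_k$. For $t>0$, Step 1 gives
\[t^{-1}D^-(\mu_1,c_*+t)\le\big\|Y\one_{Z'<(c_*+t)Y}\big\|_q\xrightarrow[t\to0]{}0 .\]
The left-hand side is continuous in $\mu$. It is also non-decreasing in $t$, because $D^-(\mu_1,\cdot)$ is convex and vanishes at $c_*$. By Dini's theorem the convergence is uniform on $\mathcal K$. So there is $t>0$ such that $D^-(k,c_*+t)\le\eps:=t/(2C_{-\delta})$ for all large $k$.

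Apply Lemma~\ref{lem:stab} with the sign $-$, $\gamma=-\delta$ and $m$ large. The finitely many remaining values of $k$ are covered by the factor $(m/k)^\delta$. We get $D^-(k,c_*+t/2)\to0$, which contradicts the definition of $c_*$.

\step{3}{Conclusion.} The constant family $\mu^*$ thus belongs to $\mathcal K$. Let $\eps>0$. Since $D^\pm(k,c_*)$ is bounded, there are arbitrarily large $m$ such that $D^\pm(k,c_*)\le\eps(m/k)^\delta$ for all $k\le m$ and both signs. Also $e_k^+=O(k^{-\delta})$, by $\mathrm H(a)$. Lemma~\ref{lem:stab} gives $D^\pm(k,c_*\pm C_{-\delta}\eps)\to0$. As $\eps$ is arbitrary, $Z_k$ converges for $W$ to $Z_\infty=c_*Y$.
\end{proof}

\section{The value of the exponent}\label{sec:value}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Let $\psi(y)=(1-e^{-y})^2$. For a large integer $m$, put $\psi_m(\pi)=\psi(m^{-a}\LIS(\pi))$ and
\[Q(\pi)=\psi_m(\pi)-\sum_{v\text{ child of the root}}\psi_m(\pi_v),\qquad I_m=\sum_{k\ge1}kw_k\,\E_kQ .\]
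The series converges absolutely, even term by term in $Q$. We evaluate it in two ways.

\step{1}{The linear terms cancel.} Group the terms according to the label $l$ of the child. By \eqref{eq:step}, $I_m=\sum_l(l-l^*)w_l\E_l\psi_m$, where
\[l^*=\frac16\Big((l+1)+\sum_{i\ge0}\bar w_i(l+1+i)+\sum_{r\ge1}\sum_{j=0}^lw_r\rho^j(l+1+r-j)\Big)+O\big((3/4)^l\big).\]
The four terms come from a unary step, the child $R$, the child $L$ of a binary step, and the free blocks. Extending the sum to all $j\ge0$ costs $O(l\rho^l)$. Using \eqref{eq:sums}, $\sum\rho^j=9$ and $\sum j\rho^j=72$, the bracket then becomes
\[(1+2+3)(l+1)+6+12-24=6l .\]
So $l-l^*=O(l\rho^l)$. Since $\psi(y)\le y^q$, we have $\E_l\psi_m\le C(l/m)^{aq}$. As $aq>2$, we obtain
\begin{equation}\label{eq:small}
I_m=o(m^{-2}).
\end{equation}

\step{2}{The limit of $m^2I_m$.} Let $y=m^{-a}\LIS(L)$ and $y'=m^{-a}\LIS(R)$, with $y'=0$ in a unary step. Let $m^az$ be one plus the total $\LIS$ of the free blocks. Then $y\vee y'\le m^{-a}\LIS(\pi)\le y+y'+z$. Since $0\le\psi\le1$ and $0\le\psi'(t)\le2(t\wedge1)$,
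\begin{equation}\label{eq:dom}
|Q|\le C(y\wedge1)(y'\wedge1)+Cz\big((y+y')\wedge1\big)+Cz^q .
\end{equation}
The variables $y,y',z$ are independent given the step, and $j$ has an exponential tail. So the last two terms have mean $O\big(m^{-a}((k/m)^a\wedge1)+m^{-aq}\big)$. They contribute $O(m^{-a-1/2}+m^{-aq})=o(m^{-2})$ to $I_m$.

The pair $(i,r)$ has weight $\frac16(i+r+1)\bar w_iw_r$ in $I_m$. Thus $m^2I_m$ is a Riemann sum in $(x,x')=(i/m,r/m)$. The part coming from the first term of \eqref{eq:dom} is dominated by
\[C(x+x')(xx')^{-5/2}(x^a\wedge1)(x'^a\wedge1),\]
which is integrable because $a>3/2$.

Now let $(i/m,r/m)$ tend to $(x,x')\in(0,\infty)^2$, and resolve the step. This takes $O(m)$ steps. By \eqref{eq:light}, the entries removed from $L$ contribute $O(m\cdot m^{a-3/2})=o(m^a)$ to $\LIS$ on average. By Lemma~\ref{lem:sign} and Theorem~\ref{thm:exist}, the conditional mean of $Q$ tends to $\frac12\E\Psi(x^aZ_\infty,x'^aZ'_\infty)$. Here $Z'_\infty$ is an independent copy of $Z_\infty$, and
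\begin{align*}
\Psi(y,y')&=\psi(y+y')+\psi(y\vee y')-2\psi(y)-2\psi(y')\\
&=\big[\psi(y+y')-\psi(y)-\psi(y')\big]-\psi(y\wedge y').
\end{align*}
By dominated convergence, \eqref{eq:small} and the symmetry of $\Psi$,
\[\iint x^{-3/2}x'^{-5/2}\,\E\Psi(x^aZ_\infty,x'^aZ'_\infty)\,\dd x\,\dd x'=0 .\]

\step{3}{The computation.} Put $\theta=2/a\in[1,4/3)$, $\beta=\theta/4$ and $\beta'=3\theta/4$. Substitute $y=x^aZ_\infty$ and $y'=x'^aZ'_\infty$. The unknown law factors out as $\E[Z_\infty^\beta]\,\E[Z_\infty^{\beta'}]\in(0,\infty)$, and we are left with
\[\iint\Psi(y,y')\,\beta y^{-1-\beta}\,\beta'y'^{-1-\beta'}\,\dd y\,\dd y'=0 .\]
Write $\psi=2f_1-f_2$ with $f_u(y)=1-e^{-uy}$. We have $f_u(y+y')-f_u(y)-f_u(y')=-f_u(y)f_u(y')$ and $\int f_u(y)\beta y^{-1-\beta}\dd y=u^\beta\Gamma(1-\beta)$. Also, the set $\{y\wedge y'>t\}$ has mass $t^{-\theta}$. The identity becomes
\[(2^\theta-2)\,\Gamma(1-\beta)\Gamma(1-\beta')=\int_0^\infty\psi'(t)\,t^{-\theta}\,\dd t .\]
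The right-hand side is positive, so $\theta>1$. It then equals $(2-2^\theta)\Gamma(1-\theta)$. Hence
\[\Gamma(1-\theta/4)\,\Gamma(1-3\theta/4)=-\Gamma(1-\theta)=\frac{\Gamma(2-\theta)}{\theta-1},\]
which is \eqref{eq:alpha} for $\alpha=1/\theta=a/2\in(3/4,1)$.

On $(1,4/3)$ the left-hand side increases with $\theta$, because $\Gamma$ decreases on $(0,1)$. The right-hand side decreases, because its logarithmic derivative is at most $-\Gamma'(2/3)/\Gamma(2/3)-3<0$. So the solution is unique.
\end{proof}

\section{Conditioning on the size}\label{sec:size}

We deduce Theorem~\ref{thm:main} in two stages. We first fix both the label and the size. We then show that most of $\sigma_n$ is carried by one vertex whose label has order $\sqrt n$.

\subsection{Fixing the label and the size}

\begin{lem}[Joint convergence]\label{lem:joint}
Under $\P_k$, the pair $(|\pi|/k^2,Z(\pi))$ converges in law to a pair $(S,Z_\infty)$. If $(S_i,Z'_i)$ are i.i.d.\ copies of it, independent of the cell system, then $(\sum A_i^2S_i,\Phi(A_i^aZ'_i))$ has the same law.
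\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:coupling} to $\pi$, then to each $\pi_i$, and so on for $t$ generations. For a cell $v$ of generation $t$, let $\ell_v$ be the product of the sizes along its ancestry. Let $\Phi_t$ be the composition of the maps $\Phi$. For fixed $t$, our pair equals
\[\Big(\sum_v\ell_v^2\,|\pi_v|/k_v^2,\ \Phi_t\big(\ell_v^aZ(\pi_v)\big)\Big)\]
up to an error that tends to $0$ in probability. Here cells without a representative contribute $0$.

Given the exploration and the cells, each coordinate is a function of independent terms, and is $1$-Lipschitz in each term. By \eqref{eq:vbe} and \eqref{eq:contr}, its $L^q$ distance to its conditional mean is at most $C(\E\sum\ell_v^{aq})^{1/q}\le C\,200^{-t}$. The two conditional means involve only the marginal laws of $|\pi_v|/k_v^2$ and of $Z(\pi_v)$, which converge for $W$. So as $k\to\infty$ they approach fixed functions of the cells. Letting $t\to\infty$ shows that the laws of the pairs form a Cauchy sequence. The case $t=1$ then gives the last claim.
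\end{proof}

\begin{prop}[Local version]\label{prop:local}
There are laws $\nu_t$ on $[0,\infty]$, depending continuously on $t>0$, such that the law of $Z(\pi)$ under $\P_k(\,\cdot\mid|\pi|=n)$ tends to $\nu_t$ whenever $k\to\infty$ and $n/k^2\to t$. For almost every $t$ we have $\nu_t((0,\infty))=1$. For all $t$ and all finite $z$ we have $\nu_t((z,\infty])>0$.
\end{prop}

\begin{proof}
We use the coupling of Proposition~\ref{prop:coupling}, and write $g_l(n)=\P_l(|\pi|=n)$. Let $U\ge0$ be a function of $\mathcal G$ and of the pending permutations other than $\pi_i$. Then
\begin{equation}\label{eq:smooth}
k^2\,\E[U;\,i\in J,\,|\pi|=n]=\E\big[U\,k^2g_{k_i}\big(n-(|\pi|-|\pi_i|)\big);\,i\in J\big].
\end{equation}
For $i=1$ this is at most $C\,\E U$, by Lemma~\ref{lem:size} and because $A_1\ge\eps_0/2$. For $i=1$ and $U=1$ it tends to $\E[A_1^{-2}g(A_1^{-2}(t-\sum_{i\ge2}A_i^2S_i))]$. As a function of $t$, this is a continuous density of $\sum A_i^2S_i$, so it equals $g(t)$. Hence $k^2\P(1\notin J,|\pi|=n)\to0$.

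Let $\varphi$ be bounded and Lipschitz, and put $Z^{(i)}=k^{-a}\Phi(\LIS(\pi_{i'})\one_{i'\in J\setminus\{i\}})$. Fix $i\ge2$ and $\eta>0$. If $i\in J$, then
\[0\le Z(\pi)-Z^{(i)}\le k^{-a}\big(\Delta+\LIS(\pi_i)\big),\]
and this bound does not involve $\pi_1$. In $k^2\E[\varphi(Z(\pi));|\pi|=n]$, replace $\varphi(Z(\pi))$ by
\[U=\varphi(Z^{(i)})\one\{1\in J,\ i\in J,\ A_i\ge\eta\}.\]
By \eqref{eq:smooth} with the index $1$, the error is at most $C\,\E A_i^a+C\,\P(A_i<\eta)+o(1)$. By \eqref{eq:smooth} with the index $i$, and Lemmas~\ref{lem:size} and~\ref{lem:joint}, the new expression converges. Let $\eta\to0$ and then $i\to\infty$. We conclude that $k^2\E[\varphi(Z(\pi));|\pi|=n]$ has a limit depending only on $t$ and $\varphi$.

This defines $\nu_t$. Since the convergence holds along every sequence, it is locally uniform and $\nu_t$ is continuous in $t$. Summing over $n$ shows that $g(t)\dd t\,\nu_t(\dd z)$ is the law of $(S,Z_\infty)$. So $\nu_t((0,\infty))=1$ for almost every $t$.

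For the last claim we use $Z(\pi)\ge Z^{(1)}$ and \eqref{eq:smooth} with the index $1$. As $g>0$ on $(0,\infty)$, it suffices to show that for every $z$,
\begin{equation}\label{eq:unb}
\P\Big(\sum_{i\ge2}A_i^2S_i<t,\ \Phi(A_i^aZ'_i\one_{i\ge2})>z\Big)>0 .
\end{equation}
Choose $B$ with $\P(S\le B,Z_\infty\ge1/B)>0$. Take $y>0$ small and $M=\lfloor t/(8By^2)\rfloor$. The process $\xi$ has no positive jumps and is not monotone. So with positive probability, the first cell emits a daughter of size in $[y,2y]$ at a $\oplus$ split, and then returns to size $1$ before freezing. By the Markov property it can do so $M$ times. With positive probability, these $M$ daughters all have $S_i\le B$ and $Z'_i\ge1/B$. They then contribute at most $t/2$ to the sum in \eqref{eq:unb}, and at least $My^a/B$ to $\Phi$. The latter exceeds $z$ for small $y$, since $a<2$. The other cells contribute less than $t/2$ with positive conditional probability, because $0$ is in the support of $S$.
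\end{proof}

\subsection{The spine}

The \textbf{context} of a vertex $v$ is the tree with the subtree of $v$ erased and the label $k_v$ kept. Its \emph{size} is $|\pi|-|\pi_v|$. Its \emph{cost} is the number of strict ancestors of $v$, plus the total $\LIS$ of the subtrees branching off the path to $v$. The cost bounds $\LIS(\pi)-\LIS(\pi_v)$.

We use $h$ to define a spine, by the size-biasing of \cite{LPP}. Under $\widehat\P$, the label $K_0$ of the root has its law under $\P_\free$ biased by $h/h_*$. From a spine vertex of label $k$, we choose the offspring together with a distinguished child $v$, with weight $h(k_v)/h(k)$ relative to $\P_k$. This is a probability by \eqref{eq:harm}. The spine continues at $v$, and the other children receive ordinary subtrees. Its labels $K_0,K_1,\dots$ form a Markov chain on $\{2,3,\dots\}$. Let $\tau_m$ be the first time that $K_t\ge m$.

\begin{lem}[Reaching a large label]\label{lem:spine}
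Under $\widehat\P$, the context at time $\tau_m$ has mean size $O(m^2)$ and mean cost $O(m^a)$. The largest upward jump of $K$ until then has mean $O(m^{3/8})$.
\end{lem}

\begin{proof}
By \eqref{eq:d} and \eqref{eq:drift}, as $k\to\infty$,
\[\lambda_k\Big(\E_k\sum_v\frac{V(k_v)^2}{V(k)^2}-1\Big)\to\int\big(-2x^2+(2x-x^2)^2+x^4\big)\Lambda(\dd x)=2\int x^2(1-x)^2\Lambda(\dd x)>0 .\]
Combine this with \eqref{eq:harm}, and note that the mean number of children of label $1$ is bounded. For a large constant $M$, the function $f=(V^2-MV)/h$ then has drift at least $k^{-1/2}/C$ under $\widehat\P$ at every $k\ge2$. Also $|f(k)|\le Ck$.

A label can only increase through $j$ or through a free block, so the upward jumps of $K$ have uniformly bounded fourth moments. For $\tau=\tau_m\wedge t$, the largest upward jump until time $\tau$ therefore has mean at most $C(\widehat\E\tau)^{1/4}$. Optional stopping for $f$ gives
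\[m^{-1/2}\,\widehat\E\tau\le Cm+C(\widehat\E\tau)^{1/4}.\]
Hence $\widehat\E\tau_m=O(m^{3/2})$, which also proves the last claim.

Let $s\in\{a,2\}$. At a spine vertex of label $k$, the sum of $k_{v'}^s$ over the children $v'$ off the spine has mean
\[\frac1{h(k)}\E_k\sum_{v\ne v'}h(k_v)k_{v'}^s\le Ck^{s-3/2}.\]
This follows from the bound on $\P_k(d)$, treating separately the cases where $v$ is heavy and where it is not. Summing over the $\tau_m$ steps and using $\mathrm H(a)$ and $\E_k|\pi|=V(k)$ finishes the proof.
\end{proof}

\subsection{The scaling limit result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The permutation $\sigma_n$ has law $\P_\free(\,\cdot\mid|\pi|=n)$, and $a=2\alpha$ by Theorem~\ref{thm:value}. Fix a small $\eps>0$. Constants below do not depend on $\eps$.

\step{1}{Extracting a vertex with a large label.} For $u\in[u_0,u_0+1]$, put $m(u)=\lceil e^u\sqrt n\rceil$. Consider a vertex that is the first on its ancestral line to have a label at least $m(u)$. Call its context \emph{$u$-good} if it has size at most $\eps n$, cost at most $\eps n^\alpha$, and final label at most $m(u)+n^{1/4}$. Let $\mathcal A$ be the event that the context of the spine at time $\tau_{m(u)}$ is $u$-good for all $u\in[u_0,u_0+1]$. Size and cost increase along the spine. By Lemma~\ref{lem:spine}, we can therefore choose $u_0=u_0(\eps)$ with $e^{2u_0+2}\le\eps$ and $\widehat\P(\mathcal A)\ge1-\eps$ for large $n$.

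Fix $u$ and a $u$-good context of size $n'$ and final label $k$. The probability that it occurs in $\sigma_n$, divided by its probability under $\widehat\P$, is
\[\frac{h_*\,\P_k(|\pi|=n-n')}{h(k)\,\P_\free(|\pi|=n)}=(1+o(1))\Big(1-\frac{n'}n\Big)^{-5/2}\exp\Big(-\frac{k^2}{9(n-n')}\Big)=1+O(\eps),\]
by Lemma~\ref{lem:size}. At most one $u$-good context occurs in $\sigma_n$, since the corresponding subtrees are disjoint and have size above $n/2$. Hence exactly one occurs with probability $1-O(\eps)$. Given the context, the permutation at its final vertex has law $\P_k(\,\cdot\mid|\pi|=n-n')$.

Let $\tilde\nu_t$ be the image of $\nu_t$ under $z\mapsto z/t^\alpha$. Let $n'(u)$ be the size of the context of the spine at time $\tau_{m(u)}$, and put $t(u)=e^{-2u}(1-n'(u)/n)$. Take a continuous non-decreasing $\varphi:[0,\infty]\to[0,1]$. Write $\varphi_-(z)=\varphi((1-\eps)z)$ and $\varphi_+(z)=\varphi(z+\eps)$. Applying Proposition~\ref{prop:local} and averaging over $u$, we get
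\begin{align}
\E\varphi\big(n^{-\alpha}\LIS(\sigma_n)\big)&\ge(1-C\eps)\,\widehat\E\Big[\int_{u_0}^{u_0+1}\tilde\nu_{t(u)}(\varphi_-)\,\dd u;\ \mathcal A\Big]-o(1),\label{eq:low}\\
\E\varphi\big(n^{-\alpha}\LIS(\sigma_n)\big)&\le\widehat\E\Big[\int_{u_0}^{u_0+1}\tilde\nu_{t(u)}(\varphi_+)\,\dd u;\ \mathcal A\Big]+C\eps+o(1).\label{eq:up}
\end{align}

\step{2}{Removing the dependence on $n$.} The function $n'(u)$ is non-decreasing. On $\mathcal A$, the map $u\mapsto-\frac12\log t(u)$ is therefore the identity plus a non-decreasing function with values in $[0,\eps]$. It sends Lebesgue measure on $[u_0,u_0+1]$ to a probability measure that is dominated by Lebesgue measure on $[u_0,u_0+1+\eps]$. So replacing $t(u)$ by $e^{-2u}$ changes the two integrals by at most $\eps$.

Let $X_\eps$ have law $\int_{u_0}^{u_0+1}\tilde\nu_{e^{-2u}}\dd u$. This law does not depend on $n$ and is carried by $(0,\infty)$. By \eqref{eq:low} and \eqref{eq:up}, all limit points of $\E\varphi(n^{-\alpha}\LIS(\sigma_n))$ lie in
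\[\big[\,\E\varphi_-(X_\eps)-C\eps,\ \E\varphi_+(X_\eps)+C\eps\,\big].\]
Since $\sup(\varphi_+-\varphi_-)\to0$ as $\eps\to0$, the sequence $n^{-\alpha}\LIS(\sigma_n)$ converges in law to some $X\in[0,\infty]$. The same bounds give $\P(X=0)\le C\eps$ and $\P(X=\infty)\le C\eps$ for every $\eps$. Hence $X\in(0,\infty)$ almost surely.

\step{3}{The support is unbounded.} Fix $\eps$ with $C\eps<1$ in \eqref{eq:low}. Let $\varphi$ vanish on $[0,z]$ and be positive on $(z,\infty]$. By Proposition~\ref{prop:local}, $\tilde\nu_t(\varphi_-)$ is continuous and positive in $t$. On $\mathcal A$, the values $t(u)$ stay in a fixed compact subset of $(0,\infty)$. So \eqref{eq:low} gives $\E\varphi(X)>0$, that is, $\P(X>z)>0$.
\end{proof}

\end{document}
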